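\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}

\numberwithin{Lemma}{section}
\numberwithin{equation}{section}

\newcommand{\HHH}{\mathcal{H}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\LLL}{\mathcal{L}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\Fc}{\mathfrak{c}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\Ft}{\mathfrak{t}}
\newcommand{\Fu}{\mathfrak{u}}
\newcommand{\FN}{\mathfrak{N}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\QQ}{{\mathbb{Q}}}
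\newcommand{\ZZ}{{\mathbb{Z}}}

\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\DD}{DD}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Win}{Win}
\DeclareMathOperator{\cris}{cris}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\red}{red}

\renewcommand{\u}{\underline}

\begin{document}

\title[Truncated crystalline Dieudonn\'e theory]
{Truncated crystalline Dieudonn\'e theory without boundedness conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an arbitrary semiperfect ring $R$, truncated Barsotti--Tate groups of
level $n$ are classified up to isomorphism by windows over $A_{\cris}(R)/p^n$,
and every homomorphism of windows comes from the groups. The functor is an
equivalence if and only if the $p^n$-torsion of $A_{\cris}(R)$ maps to zero
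in $R$. Both results extend to all $\FF_p$-algebras, and for $p\ge 3$ to all
rings in which $p$ is nilpotent. It follows that every divided Dieudonn\'e
crystal over such a ring comes from a $p$-divisible group. An example shows
that this group need not be unique, even up to isogeny.
\end{abstract}

\maketitle

\section{Introduction}

Crystalline Dieudonn\'e theory takes its simplest form over semiperfect rings,
the $\FF_p$-algebras $R$ whose Frobenius $\phi$ is onto. Following a suggestion
in \cite{SW}, Lau \cite{Lau:Semiperfect} constructs for these rings a functor
\[
\Phi_R:\BT(R)\to\Win(R)
\]
from $p$-divisible groups to windows over $A_{\cris}(R)$. His main theorem says
that $\Phi_R$ is an equivalence when $R$ is iso-balanced, that is, when
$\Ker(\phi)^p=0$ holds in the quotient of $R$ by some nilpotent ideal.
We show that at each finite level there is a classification which needs no
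boundedness condition, and which extends to rings that are not semiperfect.

\subsection*{Truncated windows.}
Reducing all components of a window modulo $p^n$ gives a window of level $n$.
These objects consist of ordinary modules and carry no derived structure.
The functor $\Phi_R$ induces a functor
\[
\Phi_{R,n}:\BT_n(R)\to\Win_n(R)
\]
on truncated Barsotti--Tate groups of level $n$.

\begin{Thm}
\label{Th:Intro-semiperfect}
Let $R$ be any semiperfect ring, and let $n\ge 1$.
\begin{enumerate}
\item The functor $\Phi_{R,n}$ is full, essentially surjective, and
conservative. In particular it is bijective on isomorphism classes.
\item It is an equivalence if and only if the map $A_{\cris}(R)[p^n]\to R$ is zero.
\end{enumerate}
\end{Thm}

The condition in (2) allows $A_{\cris}(R)$ to have torsion. It holds whenever
$R$ lifts to a flat $\ZZ/p^{n+1}$-algebra, with or without a lift of $\phi$.
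It can fail for iso-balanced rings.

\subsection*{General base rings.}
Now let $R$ be a ring in which $p$ is nilpotent, with $pR=0$ if $p=2$.
Let $\DD_n(R)$ be the category of compatible systems of windows of level $n$
over all $R$-algebras which are semiperfect modulo $p$. Without truncation this
gives the category $\DD(R)$ of divided Dieudonn\'e crystals of
\cite{Lau:Divided}. The images of $A_{\cris}[p^n]$ in these algebras define a
nil ideal $\Fa_n(R)\subseteq R$.

\begin{Thm}
\label{Th:Intro-general}
For every such ring, the functor $\Phi_{R,n}:\BT_n(R)\to\DD_n(R)$ is full,
essentially surjective, and conservative. It is an equivalence if and only if
$\Fa_n(R)=0$.
\end{Thm}

This contains Theorem~\ref{Th:Intro-semiperfect} and is proved in
Theorems~\ref{Th:main} and~\ref{Th:criterion}.

Earlier classifications by crystalline objects restrict the base.
Lau \cite{Lau:Divided} extends his theorem to $F$-finite schemes on which
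$\Ker(\phi)$ is locally a nilpotent ideal, and to schemes with local $p$-bases.
Ansch\"utz and Le Bras \cite{ALB} treat quasisyntomic rings.
Madapusi and Mondal \cite{MM} classify finite group schemes by perfect
complexes over the classical prismatic structure sheaf, for rings which are
quasisyntomic or satisfy Lau's finiteness conditions modulo $p$.

There are also equivalences over arbitrary bases, which use other coefficients.
Gardner and Madapusi \cite{GM} describe $\BT_n$ by vector bundles on the
reduction of the syntomification modulo $p^n$, a derived stack, and this is
extended to finite group schemes in \cite{MM}. Hoff and Lau \cite{HL} describe
$p$-divisible groups by displays over the sheared Witt vectors, which are not
$p$-adically separated in general. We do not use these results.
Theorem~\ref{Th:Intro-general} says what the underived crystalline functor
retains over an arbitrary base.

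\subsection*{$p$-divisible groups and finite group schemes.}
In the limit we obtain the following; see Theorem~\ref{Th:limit} and
Corollary~\ref{Co:limit}.

\begin{Thm}
\label{Th:Intro-limit}
For every ring $R$ as in Theorem~\ref{Th:Intro-general}, the functor
$\Phi_R:\BT(R)\to\DD(R)$ is essentially surjective, and $\Phi_R(G)$ determines
each $G[p^n]$ up to isomorphism. If all $\Fa_n(R)$ vanish, then $\Phi_R$ is
an equivalence.
\end{Thm}

Corollary~\ref{Co:limit} also recovers the equivalence over iso-balanced rings.
For semiperfect $R$, the vanishing of all $\Fa_n(R)$ is necessary and sufficient
for the corresponding equivalence between kernels of isogenies of $p$-divisible
groups and cokernels of isogenies of windows (Theorem~\ref{Th:finite}).

One might hope that Theorem~\ref{Th:Intro-semiperfect}\,(1) also holds for
$n=\infty$. This is false.

\begin{Thm}
\label{Th:Intro-example}
For every $p$ there are a countable semiperfect ring and two $p$-divisible groups
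of height $3$ over it which have isomorphic windows but are not isogenous.
\end{Thm}

The construction is given in Theorem~\ref{Th:example}. Fullness also fails for
homomorphisms between truncated groups of different levels
(Remark~\ref{Rk:not-full}). We do not give an explicit necessary and sufficient
condition for $\Phi_R$ itself to be an equivalence, and for $p=2$ we treat only
$\FF_2$-algebras.

\subsection*{The method.}
The main input is Lau's theorem for quotients of perfect rings by finitely
generated ideals. For such rings we express homomorphisms of truncated groups by
extensions of windows. This gives fullness, and it presents the kernel of
$\Phi_{R,n}$ in terms of the image of $A_{\cris}(R)[p^n]$ in $W(R)$.
That image has a finite filtration whose graded pieces commute with extraction
of $p$-power roots. Hence the kernel has no higher cohomology over a finitely
generated ring, and objects and homomorphisms descend. At finite level all
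categories commute with filtered colimits of rings, which removes the
finiteness assumption.

The model for this argument is the theorem of \cite{Lau:Smoothness} that
truncated Barsotti--Tate groups form a gerbe over truncated displays.
Our formula for the kernel is parallel to Drinfeld's description
\cite{Drinfeld} of the band of that gerbe by the functor of Zink \cite{Zink}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Notation}
\label{Se:Not}

A \emph{base ring} is a ring $R$ in which the prime $p$ is nilpotent, with
$pR=0$ if $p=2$. Dieudonn\'e functors are contravariant, and we call
anti-equivalences simply equivalences. Divided powers are written $x^{[j]}$ and
are compatible with those of $p$. The Frobenius and Verschiebung of Witt vectors
are $\sigma$ and $V$.

From now on a base ring $S$ is called \emph{semiperfect} if $\phi$ is surjective
on $S/p$. In that case let $S^\flat=\varprojlim(S/p,\phi)$ and
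$J=\Ker(S^\flat\to S/p)$. We call $S$ \emph{small} if in addition $J$ is finitely
generated. For this it suffices that $S/p$ is the quotient of some perfect ring
by a finitely generated ideal, since $S^\flat$ is then the completion along that
ideal. A semiperfect ring is a quotient of some $W_r(S^\flat)$ and thus a
filtered colimit of small rings.

For semiperfect $S$ let $A(S)=A_{\cris}(S/p)$. The divided powers on $pS$ give a
surjection $A(S)\to S$, whose kernel we denote by $I(S)$. We often write $A$ and
$I$. The ring $A$ has a Frobenius lift $\sigma$, and \cite[Lemma~4.1.8]{SW}
provides a functorial $\sigma$-linear map $\sigma_1:I(S/p)\to A$ with
$p\sigma_1=\sigma$ and
\begin{equation}
\label{Eq:sigma1}
\sigma_1(pa)=\sigma(a),\qquad
\sigma_1([x]^{[j]})=\frac{(pj)!}{p\cdot j!}\,[x]^{[pj]}
\qquad(a\in A,\ x\in J,\ j\ge1).
\end{equation}
The coefficient has $p$-adic valuation $j-1$. The first formula gives
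$\sigma_1(Vw)=w$ for $w\in W(S^\flat)$. We restrict $\sigma_1$ to $I(S)$.
Finally, let
\[
\Fa_n(S)=\text{the image of }A(S)[p^n]\text{ in }S.
\]
If $p^na=p^{n+k}b$, then $a-p^kb\in A[p^n]$. Hence
\begin{equation}
\label{Eq:torsion}
A[p^n]\text{ and }(A/p^{n+k})[p^n]\text{ have the same image in }A/p^k.
\end{equation}

For any surjection $P\to S/p$ with $P$ perfect, $A/p^m$ is the PD envelope of
$W_m(P)\to S/p$. So $A(S)/p^m$ commutes with filtered colimits in $S$. The same
follows for $I/p^nI$ and $\Fa_n(S)$, because these are computed from
$A/p^{n+r}\to S$ when $p^rS=0$.

\section{Windows and truncated windows}

In this section $S$ is semiperfect.

\subsection{Prewindows}

We imitate the definition of truncated displays in \cite{Lau:Smoothness,LZ}.
A \emph{pair} consists of $A$-modules $M$, $M_1$ and linear maps
\[
I\otimes_AM\xrightarrow{\ \varepsilon\ }M_1\xrightarrow{\ \iota\ }M
\]
for which both $\iota\varepsilon$ and $\varepsilon(1\otimes\iota)$ are given by
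multiplication. We put $\bar M=\Coker(\iota)$. A \emph{prewindow} $\u M$ is a pair
with $\sigma$-linear maps $F:M\to M$ and $F_1:M_1\to M$ such that $F\iota=pF_1$
and $F_1\varepsilon(a\otimes m)=\sigma_1(a)F(m)$. Prewindows form an abelian
category in which kernels and colimits are computed componentwise.

Let $1\le n\le\infty$, where $p^\infty$ means $0$. Let $L$ and $T$ be finite
projective $A/p^n$-modules, and let $\Psi$ be a $\sigma$-linear endomorphism of
$L\oplus T$ whose linearisation is bijective. There is a unique prewindow with
\[
M=L\oplus T,\qquad M_1=L\oplus(I\otimes_AT),\qquad F_1|_L\oplus F|_T=\Psi,
\]
and with the obvious $\iota$ and $\varepsilon$.

\begin{Defn}
A \emph{window of level $n$} is a prewindow isomorphic to one of this form.
These make up a full subcategory $\Win_n(S)$. For $n=\infty$ we speak of
\emph{windows} and write $\Win(S)$.
\end{Defn}

Since $A$ is $p$-adically complete, every window of level $n$ is isomorphic to
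$\u M/p^n$ for a window $\u M$.

Let $\u M\in\Win_n(S)$, and let $\u N$ be a prewindow killed by $p^n$.
Let $C^0$ be the group of homomorphisms of the underlying pairs, and put
$C^1=\Hom_A(M,N)$. Then
\[
C^0=\Hom_A(L,N_1)\oplus\Hom_A(T,N).
\]
We use the same letter for $x\in C^0$ and for its image in $C^1$. There is a
unique $\varphi(x)\in C^1$ with $\varphi(x)F=Fx$ and $\varphi(x)F_1=F_1x$. It is
defined by $\varphi(x)\Psi=F_1x|_L\oplus Fx|_T$. Uniqueness gives
$\varphi(xx')=\varphi(x)\varphi(x')$. As in Zink's theory of displays, we form
the complex
\[
C(\u M,\u N)=[\,C^0\xrightarrow{\ d\ }C^1\,],\qquad dx=x-\varphi(x).
\]
It is exact as a functor of $\u N$, and $H^0C(\u M,\u N)=\Hom(\u M,\u N)$.

For a homomorphism $S\to S'$ of semiperfect rings, the base change $\u M_{S'}$ is
obtained by extending the scalars of $(L,T,\Psi)$. The formula for $\Hom$ shows
that $\Hom(\u M_{S'},\u N')=\Hom(\u M,\u N')$ for prewindows $\u N'$ over $S'$
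killed by $p^n$, so the base change is well defined. It also shows that for
finite $n$ the category $\Win_n(S)$ commutes with filtered colimits in $S$.

\subsection{The window of a group}

We use the results of \cite{Lau:Semiperfect} in the following form.

\begin{Thm}[Lau]
\label{Th:Lau}
The Dieudonn\'e crystal and its Hodge filtration give additive functors
$\Phi_S:\BT(S)\to\Win(S)$ which commute with base change. A complex
$G'\to G\to G''$ is short exact if and only if its image under $\Phi_S$ is.
If $S$ is small, then $\Phi_S$ is an equivalence.
\end{Thm}

\begin{proof}
For $pS=0$ the functor and the equivalence are
\cite[Theorems 6.3 and 7.10]{Lau:Semiperfect}; small $\FF_p$-algebras are
iso-balanced by \cite[Remark~4.9]{Lau:Semiperfect}. The extension to general $S$
for $p\ge3$ is as in \cite[Proposition~9.7]{Lau:Semiperfect}. Namely, a window
over $S$ is the same as a window over $S/p$ with a lift of its Hodge filtration
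to a direct summand of $M\otimes_AS$. The same holds for $p$-divisible groups by
\cite{Messing}, because the divided powers on $pS$ are nilpotent.

Short exactness can be tested over the residue fields of $S$. For groups this is
the fibre criterion for flatness. For windows it holds because exactness is
equivalent to exactness for the finite projective modules $M$ and $\bar M$, and
$I$ lies in the radical of $A$. The residue fields are perfect, so classical
Dieudonn\'e theory applies.
\end{proof}

\begin{Lemma}
\label{Le:lift}
Every object of $\BT_n(S)$ is isomorphic to $G[p^n]$ for some $G\in\BT(S)$.
\end{Lemma}

\begin{proof}
The ring $S_{\red}$ is perfect. Over a perfect ring, $\BT_n$ and $\BT$ are
equivalent to truncated displays and to displays, compatibly with truncation
\cite[Theorem~6.4]{Lau:Smoothness}. Truncated displays lift to displays, so the
lemma holds over $S_{\red}$. The truncation maps between the algebraic stacks of
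truncated Barsotti--Tate groups are smooth by \cite[Theorem~4.4]{Illusie}.
Thus a solution over $S_{\red}$ lifts to $S$ level by level.
\end{proof}

For a finite locally free commutative $p$-group scheme $K$ over $S$ we define a
prewindow
\[
\Phi_S(K)=\varinjlim_{f:K\to H}\Phi_S(H),
\]
the colimit over all homomorphisms from $K$ to $p$-divisible groups. It is
functorial in $K$. We write $f^*:\Phi_S(H)\to\Phi_S(K)$ for the canonical maps.

Assume that we have an exact sequence
\begin{equation}
\label{Eq:resolution}
0\to K\xrightarrow{\ i\ }G^0\xrightarrow{\ u\ }G^1\to0
\end{equation}
with $G^0,G^1\in\BT(S)$. Its pushout along $f:K\to H$ consists of an extension of
$p$-divisible groups and a lift of $u$,
\begin{equation}
\label{Eq:pushout}
0\to H\xrightarrow{\ j\ }E\to G^1\to0,\qquad s:G^0\to E,
\end{equation}
and $f$ is recovered from $si=jf$. In this way $\Hom(K,H)$ is the group of
isomorphism classes of data \eqref{Eq:pushout} under the Baer sum.

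\begin{Lemma}
\label{Le:coker}
The map $i^*$ induces an isomorphism $\Coker\Phi_S(u)\cong\Phi_S(K)$.
\end{Lemma}

\begin{proof}
Let $Q$ be the cokernel. Since $ui$ factors through the zero group, $i^*$ induces
a map $Q\to\Phi_S(K)$. For each $f$, exactness of $\Phi_S$ gives a unique
$\theta_f:\Phi_S(H)\to Q$ such that $\theta_f\Phi_S(j)$ is induced by $\Phi_S(s)$.
These maps are natural in $(H,f)$ and define $\theta:\Phi_S(K)\to Q$. The relation
$si=jf$ gives $i^*\theta_f=f^*$, so $i^*\theta=\id$. For $f=i$ the maps $s$ and $j$
have a common left inverse, so $\theta_i$ is the projection and $\theta i^*=\id$.
\end{proof}

In particular $\Phi_S(G[p^n])=\Phi_S(G)/p^n$. By Lemma~\ref{Le:lift} we obtain
additive functors
\[
\Phi_{S,n}:\BT_n(S)\to\Win_n(S)
\]
which commute with base change and with truncation.

\section{Homomorphisms of truncated groups}

In this section $S$ is a semiperfect ring for which $\Phi_S$ is an equivalence,
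for example a small ring. We denote a homomorphism of $p$-divisible groups and
its image under $\Phi_S$ by the same letter.

\begin{Prop}
\label{Pr:Hom}
In the situation of \eqref{Eq:resolution} let $\u N^k=\Phi_S(G^k)$, and let
$\u M=\Phi_S(H)$ with $H\in\BT(S)$. There is an isomorphism
\[
\Hom(K,H)\cong
\frac{\{(x,y)\in C^0(\u M,\u N^0)\times C^1(\u M,\u N^1)\mid dx=uy\}}
{\{(uz,dz)\mid z\in C^0(\u M,\u N^1)\}},
\]
compatible with base change. If $f$ corresponds to $(x,y)$, then
$f^*:\u M\to\u N^0/u\u N^1$ is induced by $x$.
\end{Prop}

\begin{proof}
By Theorem~\ref{Th:Lau}, data \eqref{Eq:pushout} correspond to extensions of
windows $0\to\u N^1\to\u E\to\u M\to0$ with a homomorphism $s:\u E\to\u N^0$ that
extends $u$. Since $C^0(\u M,-)$ is exact, there is a section
$e\in C^0(\u M,\u E)$. Put $y=de$ and $x=se$. Then $y$ has values in $N^1$, and
$dx=uy$. Replacing $e$ by $e+z$ adds $(uz,dz)$.

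The section $e$ identifies $\u E$ with the window $\u E_y$ which arises from
$\u N^1\oplus\u M$ by composing $F$ and $F_1$ with
$\left(\begin{smallmatrix}1&-y\\0&1\end{smallmatrix}\right)$, and it identifies $s$
with $(u,x)$. Conversely, $(u,x):\u E_y\to\u N^0$ is a homomorphism whenever
$dx=uy$. This gives the bijection, and Baer sums correspond to sums.
The last assertion is the formula $f^*=i^*\theta_f$ from the proof of
Lemma~\ref{Le:coker}.
\end{proof}

We apply this with $G^0=G^1=G$, $u=p^n$, and $\u N=\Phi_S(G)$.

\begin{Lemma}
\label{Le:composition}
Assume that $f:G[p^n]\to H[p^n]$ corresponds to $(x,y)$.
\begin{enumerate}
\item For $m\le n$, the restriction of $f$ to $G[p^m]$ corresponds to
$(x,p^{n-m}y)$.
\item If $f':H[p^n]\to H'[p^n]$ corresponds to $(x',y')$, then $f'f$ corresponds
to $(xx',\,xy'+y\varphi(x'))$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The map $(a,b)\mapsto(p^{n-m}a,b)$ is a homomorphism $\u E_y\to\u E_{p^{n-m}y}$
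which commutes with the maps $s$ and $j$. This gives (1).

For (2) let $y''=xy'+y\varphi(x')$. Then $d(xx')=p^ny''$, so $(xx',y'')$ defines
a homomorphism $f''$. Let $\u M'=\Phi_S(H')$, and let $\u P$ be the window which
arises from $\u N\oplus\u M\oplus\u M'$ by composing $F$ and $F_1$ with
\[
\begin{pmatrix}1&-p^ny&-y\varphi(x')\\0&1&-y'\\0&0&1\end{pmatrix}.
\]
The relations $dx=p^ny$ and $dx'=p^ny'$ show that the following are homomorphisms:
\begin{align*}
q_1&:\u P\to\u E_y, & (a,b,c)&\mapsto(a,\,p^nb+x'c),\\
q_2&:\u P\to\u E_{y'}, & (a,b,c)&\mapsto(b,\,c),\\
q_3&:\u P\to\u E_{y''}, & (a,b,c)&\mapsto(a+xb,\,c).
\end{align*}
The corresponding homomorphisms of groups satisfy $q_1s=q_3s''$ and $q_1j=q_2s'$,
and $k=q_2j'=q_3j''$ is a monomorphism. On $G[p^n]$ we get
\[
kf''=q_3s''=q_1s=q_1jf=q_2s'f=kf'f.\qedhere
\]
\end{proof}

By Lemma~\ref{Le:composition} the kernel of $\Phi_{S,n}$ can be described in terms
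of the truncated windows alone. For $\u M,\u N\in\Win_n(S)$ let
\[
\HHH=\Hom_A(M,N),\qquad \LLL=\Hom_S(\Ker(M/IM\to\bar M),\,\bar N).
\]
These are finite projective modules over $A/p^n$ and $S/p^n$, and there is a
natural surjection $\HHH\to\LLL$. Choose windows which lift $\u M$ and $\u N$,
let $C$ be their complex, and put $D=C[p^n]$. Then
\begin{equation}
\label{Eq:D}
D^1=A[p^n]\otimes_A\HHH,\qquad D^0=\Ker(D^1\to\Fa_n(S)\otimes_S\LLL).
\end{equation}
A homomorphism of truncated windows lifts to a homomorphism of pairs $x$ with
$\varphi(x)\equiv x$ modulo $p^n$, and composition with such an $x$ commutes with
$d$ on elements killed by $p^n$. Hence the complex $D$ is independent of the lifts
and functorial in $\u M$, $\u N$, and $S$. Let
\[
\KKK_S(\u M,\u N)=H^1(D).
\]

\begin{Cor}
\label{Co:small}
The functor $\Phi_{S,n}$ is full and essentially surjective, and $H^0(D)=0$.
For $G,H\in\BT_n(S)$ with windows $\u N$ and $\u M$ there is an exact sequence
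\[
0\to\KKK_S(\u M,\u N)\to\Hom(G,H)\to\Hom(\u M,\u N)\to0,
\]
natural in $G$, $H$, and $S$. On the first term, truncation to level $m$ is
induced by $p^{n-m}:A[p^n]\to A[p^m]$.
\end{Cor}

\begin{proof}
Essential surjectivity holds because truncated windows lift to windows. The group
$H^0(D)$ is the $p^n$-torsion in a group of homomorphisms of $p$-divisible groups,
so it is zero. Lift $G$ and $H$ by Lemma~\ref{Le:lift}. We have
$\Hom(\u M,\u N)=H^0(C/p^n)$, and by Proposition~\ref{Pr:Hom} the map from
$\Hom(G,H)$ is $(x,y)\mapsto x$. It is surjective. Its kernel consists of the
$(0,y)$ with $p^ny=0$, modulo the $(0,dz)$ with $p^nz=0$, and this is $H^1(D)$.
By Lemma~\ref{Le:composition} the two compositions of $(0,y)$ with an element
$(x',y')$ are $(0,x'y)$ and $(0,y\varphi(x'))=(0,yx')$. This proves naturality
in $G$ and $H$, and in particular independence of the lifts. The last assertion
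is Lemma~\ref{Le:composition}\,(1).
\end{proof}

\section{The torsion of \texorpdfstring{$A_{\cris}$}{Acris}}

Let $S$ be a semiperfect $\FF_p$-algebra. Let $\FN\subseteq A$ be the $p$-adic
closure of the ideal generated by the $[x]^{[j]}$ with $x\in J$ and $j\ge1$.
By \eqref{Eq:sigma1} this ideal is stable under $\sigma_1$, and
\begin{equation}
\label{Eq:contract}
\sigma_1^{k+1}(\FN)\subseteq p^kA.
\end{equation}
The map $W(S^\flat)\to A/\FN$ is surjective because this holds modulo $p$.

Let $W(J_*)\subseteq W(S^\flat)$ be the ideal of all $w$ with $w_k\in J^{p^k}$ for
all $k$. We apply \cite[Lemmas 7.4 and 7.6]{Lau:Semiperfect} to the sequence
$(J^{p^k})_k$ and to the constant sequence $J$. This gives homomorphisms of
$W(S^\flat)$-algebras
\[
A\to W(S^\flat)/W(J_*)\to W(S)
\]
such that the first one kills $\FN$ and the composition $\pi$ satisfies
$\pi\sigma_1=V^{-1}\pi$ on $I$. We define an ideal of $W(S)$ by
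\[
\Ft_n(S)=\pi(A[p^n]).
\]
For a subgroup $\Ft$ of a ring of Witt vectors we write $\Ft^-=\{w\mid Vw\in\Ft\}$.
The formula for $\pi\sigma_1$ shows that $\Ft_n(S)^-\subseteq\Ft_n(S)$. The image
of $\Ft_n(S)$ in $S$ is $\Fa_n(S)$. Therefore
\begin{equation}
\label{Eq:a-t}
\Fa_n(S)=0\quad\Longrightarrow\quad\Ft_n(S)=0.
\end{equation}
If $t\in A[p^n]$ is written as $t=w+\nu$ with $w\in W(S^\flat)$ and $\nu\in\FN$,
then $p^nw\in W(J_*)$, which means that
\begin{equation}
\label{Eq:coordinates}
w_k^{p^n}\in J^{p^{n+k}}\qquad(k\ge0).
\end{equation}

\begin{Lemma}
\label{Le:torsion}
Assume that $J$ is generated by at most $p^c$ elements.
\begin{enumerate}
\item Each $t\in\Ft_n(S)$ has $t_k=0$ for $k\ge c$.
\item The closed ideal $\Fn=A[p^n]\cap\Ker(\pi)$ lies in $I$ and is stable under
$\sigma_1$, and $\sigma_1^{c+k+1}(\Fn)\subseteq p^kA$ for all $k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
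We have $J^{p^{c+k}}\subseteq\phi^k(J)$ for all $k$. So for $t=w+\nu$ in $A[p^n]$,
\eqref{Eq:coordinates} gives $w_{c+k}\in\phi^k(J)$. This proves (1), and it shows
that $w'=\sum_kp^k[w_{c+k}^{1/p^k}]$ lies in $\FN$. If $t\in\Fn$, then all $w_k$
lie in $J$. From $w=\sum_{k<c}V^k[w_k]+V^cw'$ we get
\[
\sigma_1^c(t)=\sum_{k<c}\sigma_1^{c-k}([w_k])+w'+\sigma_1^c(\nu)\in\FN.
\]
Now \eqref{Eq:contract} gives the inclusion in (2). The other assertions follow
from $\pi\sigma_1=V^{-1}\pi$.
\end{proof}

\begin{Prop}
\label{Pr:kernel}
Let $S$ be any small ring, let $\u M,\u N\in\Win_n(S)$, and write
$\KKK_S=\KKK_S(\u M,\u N)$. There is a natural exact sequence
\begin{equation}
\label{Eq:K-mixed}
0\to(\Fa_n(S)\cap pS)\otimes_S\LLL\to\KKK_S\to\KKK_{S/p}\to0.
\end{equation}
If $pS=0$, there is a natural exact sequence
\begin{equation}
\label{Eq:K-equal}
0\to\bar D^0\xrightarrow{\ d\ }\bar D^1\to\KKK_S\to0,
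\end{equation}
where $\bar D^1=\Ft_n(S)\otimes_A\HHH$ and
$\bar D^0=\Ker(\bar D^1\to\Fa_n(S)\otimes_S\LLL)$.
\end{Prop}

\begin{proof}
By \eqref{Eq:D}, the complex $D$ for $S$ is a subcomplex of the one for $S/p$, and
the quotient is $(\Fa_n(S)\cap pS)\otimes\LLL$ in degree $0$. Since $H^0$ vanishes
by Corollary~\ref{Co:small}, we get \eqref{Eq:K-mixed}.

Let $pS=0$. Then $\Fn\otimes\HHH\subseteq D^0$. For $a\in\Fn$ and $h\in\HHH$ we have
$\varphi(a\otimes h)=\sigma_1(a)\otimes h'$, where $h'\Psi=Fh|_L\oplus pFh|_T$.
By Lemma~\ref{Le:torsion} the powers of $\varphi$ tend to zero on
$\Fn\otimes\HHH$, which is a closed submodule of $C^1$. Thus $d=1-\varphi$ is
bijective on $\Fn\otimes\HHH$. The quotient of $D$ by this acyclic subcomplex is
$[\bar D^0\to\bar D^1]$, and \eqref{Eq:K-equal} follows.
\end{proof}

\section{Descent}

\subsection{Root covers}

A family $(a_i)$ of elements of a base ring $R$ defines a faithfully flat algebra
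\[
R^0=R[X_i^{1/p^\infty}]/(X_i-a_i),
\]
which we call a \emph{root cover}. Such covers are also the basis of the descent
arguments in \cite{Lau:Divided}. Let $R^j$ be the $(j+1)$-fold tensor power of
$R^0$ over $R$. The coface maps of the cosimplicial ring $R^\bullet$ are again root
covers. All $R^j$ are semiperfect if $R$ is semiperfect or if the $a_i$ generate
the ring $R$. They are small if the $a_i$ form a finite set of generators.

\begin{Lemma}
\label{Le:flat}
Let $S$ be semiperfect with a root cover $S^0$. Then $A(S^0)/p^m$ is faithfully
flat over $A(S)/p^m$, and its tensor powers are the rings $A(S^j)/p^m$.
\end{Lemma}

\begin{proof}
Let $B=A(S)/p^m$, choose lifts $b_i\in B$ of the images of the $a_i$ in $S/p$, and
put $Y_i=X_i-b_i$. Consider
\[
B'=B\langle Y_i\rangle\otimes_{B[Y_i]}B[X_i^{1/p^\infty}].
\]
This ring is free over the PD polynomial ring $B\langle Y_i\rangle$. So the divided
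powers extend and make $B'$ a PD extension of $S^0/p$. Let $B''$ be any PD extension
of $S^0/p$ killed by $p^m$. It receives a unique PD homomorphism from $B$, and the
compatible systems of roots $X_i^{1/p^k}$ lift uniquely to $B''$. Hence $B'$ is
universal, that is, $B'=A(S^0)/p^m$. Both assertions follow from this description,
applied to $S^0$ and to $S^j$.
\end{proof}

For an ideal $\Ft\subseteq W(S)$ over a semiperfect $\FF_p$-algebra $S$ let
\[
\gr^k\Ft=\{w_k\mid w\in\Ft\cap V^kW(S)\}\subseteq S.
\]
Since $\sigma$ is surjective on $W(S)$, the subgroup $\Ft^-$ is an ideal. We have
$\gr^{k+1}\Ft=\gr^k(\Ft^-)$, so all $\gr^k\Ft$ are ideals.

\begin{Lemma}
\label{Le:base-change}
Let $S'$ be a root cover of a semiperfect ring $S$. Then $\Fa_n(S')=\Fa_n(S)S'$.
If $pS=0$, then also $\gr^k\Ft_n(S')=(\gr^k\Ft_n(S))S'$ for all $k$.
\end{Lemma}

\begin{proof}
By Lemma~\ref{Le:flat} and \eqref{Eq:torsion}, the image of $A(S')[p^n]$ in
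$A(S')/p^k$ is generated by $A(S)[p^n]$ for every $k$. This proves the first
assertion. Let $pS=0$, and write $W=W(S)$ and $W'=W(S')$. Then $\Ft_n(S')$ and
$\Ft_n(S)W'$ agree modulo each $V^kW'$. By induction on $k$ it remains to show that
\[
(\Ft W')^-=\Ft^-W'
\]
for every ideal $\Ft\subseteq W$. Put $\Fu=V(\Ft^-)W'+\Ft\cdot VW'$. The module
$\Ft W'/\Fu$ is a quotient of $\gr^0\Ft\otimes_SS'$, which injects into $S'$ by
flatness. Hence $\Ft W'\cap VW'=\Fu$. The formula $aV(b)=V(\sigma(a)b)$ gives
$\Fu=V(\Ft^-W'+\sigma(\Ft)W')$, and $\sigma(\Ft)\subseteq\Ft^-$ because $V\sigma=p$.
\end{proof}

For truncated windows the map $\iota$ need not be injective, so their descent
requires an argument.

\begin{Prop}
\label{Pr:descent}
Let $S$ be semiperfect with a root cover $S^0$, and let $n$ be finite. Then
$\Win_n(S)$ is equivalent to the category of descent data in $\Win_n(S^\bullet)$.
\end{Prop}

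\begin{proof}
Let $\Fc(S)=\Ker(I/p^nI\to A/p^n)$. The snake lemma gives
$\Fc(S)=S[p^n]/\Fa_n(S)$, so $\Fc(S^j)=\Fc(S)\otimes_SS^j$ by
Lemma~\ref{Le:base-change}. For every window of level $n$, the maps $\varepsilon$
and $\iota$ induce an exact sequence
\begin{equation}
\label{Eq:four}
0\to\Fc(S)\otimes_S\bar M\to M_1\to M\to\bar M\to0.
\end{equation}

Let $\u M^\bullet$ be a descent datum, and let $\u M=H^0(\u M^\bullet)$ as a
prewindow over $S$. By Lemma~\ref{Le:flat} and flat descent, $M$ is a finite
projective $A/p^n$-module which descends $M^\bullet$. Likewise
$H^0(\bar M^\bullet)$ is a finite projective $S/p^n$-module which descends
$\bar M^\bullet$. The map from $M/IM$ to this module is surjective because it is
so over $S^0$. Moreover $H^1(\Fc(S^\bullet)\otimes\bar M^\bullet)=0$ by flat
descent. Thus \eqref{Eq:four} is exact for $\u M$, with $\bar M=H^0(\bar M^\bullet)$.

The kernel of $A/p^n\to S/p^n$ is a nil ideal. So we can write $M=L\oplus T$ such
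that $L\to\bar M$ is zero and $T/IT\cong\bar M$. Lift $L\to M$ to a map $L\to M_1$.
By \eqref{Eq:four} and the five lemma, the map $L\oplus(I\otimes T)\to M_1$ is
bijective, and so is its analogue over $S^0$. The linearisation of
$F_1|_L\oplus F|_T$ is bijective since this holds over $S^0$. Hence $\u M$ is a
window of level $n$ which induces $\u M^\bullet$. If $\u M^\bullet$ comes from
$\u M'\in\Win_n(S)$, then $\u M'\to\u M$ is bijective, again by \eqref{Eq:four}.
\end{proof}

\subsection{Truncated divided Dieudonn\'e crystals}

\begin{Defn}
Let $R$ be a base ring. An object $\MMM$ of $\DD_n(R)$ consists of a window
$\MMM(S)$ of level $n$ for each semiperfect $R$-algebra $S$, together with
transitive isomorphisms $\MMM(S)_{S'}\cong\MMM(S')$ for all $S\to S'$.
For $n=\infty$ we write $\DD(R)$. For finite $n$ let $\Fa_n(R)$ be the ideal of
all $a\in R$ which map into $\Fa_n(S)$ for every such $S$.
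\end{Defn}

For semiperfect $R$ this gives back $\Win_n(R)$ and the earlier $\Fa_n(R)$.
In general we have functors $\Phi_{R,n}:\BT_n(R)\to\DD_n(R)$ and
$\Phi_R:\BT(R)\to\DD(R)$.

\begin{Cor}
\label{Co:descent}
Let $n$ be finite, and let $R^0$ be a semiperfect root cover of $R$. Then
$\DD_n(R)$ is the category of descent data in $\Win_n(R^\bullet)$, and
$\Fa_n(R^j)=\Fa_n(R)R^j$. Both $\DD_n$ and $\Fa_n$ commute with filtered colimits
of base rings.
\end{Cor}

\begin{proof}
For a semiperfect $R$-algebra $S$, the ring $S\otimes_RR^0$ is a root cover of $S$.
By Proposition~\ref{Pr:descent}, a descent datum over $R^\bullet$ therefore gives a
window over $S$. This construction is inverse to evaluation on $R^\bullet$.
By Lemma~\ref{Le:base-change} the ideals $\Fa_n(R^j)$ descend to an ideal of $R$,
which contains $\Fa_n(R)$. It maps into
$S\cap\Fa_n(S\otimes_RR^0)=\Fa_n(S)$ for each $S$, so it equals $\Fa_n(R)$.

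For the last assertion we use the root cover defined by all elements of $R$. It
commutes with filtered colimits, and a descent datum involves only $R^0$, $R^1$,
and $R^2$.
\end{proof}

\section{Classification of truncated groups}

In this section $n$ is finite. A cosimplicial abelian group is called acyclic if
its cohomology vanishes in positive degrees.

\subsection{Objects and homomorphisms}

\begin{Lemma}
\label{Le:acyclic}
Let $R$ be a finitely generated base ring, and let $R^0$ be the root cover defined
by a finite set of generators. For $\MMM,\NNN\in\DD_n(R)$, the cosimplicial group
\[
\KKK^\bullet=\KKK_{R^\bullet}(\MMM(R^\bullet),\NNN(R^\bullet))
\]
is acyclic. The same holds for all terms of \eqref{Eq:K-mixed} over $R^\bullet$,
and for all terms of \eqref{Eq:K-equal} if $pR=0$.
\end{Lemma}

\begin{proof}
The first term of \eqref{Eq:K-mixed} is a descent datum of modules for $R\to R^0$,
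so it is acyclic. Hence we may assume that $pR=0$. We filter $\bar D^1$ by the
groups $(\Ft_n(R^j)\cap V^kW(R^j))\otimes\HHH$. By Lemmas~\ref{Le:torsion}\,(1) and
\ref{Le:base-change} this filtration is finite, uniformly in $j$. Its graded pieces
are
\[
\gr^k\Ft_n(R^j)\otimes_{R^j}(\phi^k)^*(\HHH/I\HHH).
\]
The induced filtration of $\bar D^0$ has the same pieces for $k\ge1$, and the piece
$\Fa_n(R^j)\otimes\Ker(\HHH/I\HHH\to\LLL)$ for $k=0$. By
Lemma~\ref{Le:base-change} all these are descent data of modules. So $\bar D^0$
and $\bar D^1$ are acyclic, and \eqref{Eq:K-equal} gives the result.
\end{proof}

\begin{Thm}
\label{Th:main}
For every base ring $R$ the functor $\Phi_{R,n}$ is full, essentially surjective,
and conservative.
\end{Thm}

\begin{proof}
Over a perfect field the functor is an equivalence by Corollary~\ref{Co:small}.
A homomorphism of finite locally free group schemes is invertible if its geometric
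fibres are. So $\Phi_{R,n}$ is conservative.

Since $\BT_n$ and $\DD_n$ commute with filtered colimits, for the other assertions
we may assume that $R$ is finitely generated. Take $R^\bullet$ as in
Lemma~\ref{Le:acyclic}. The rings $R^j$ are small, so Corollary~\ref{Co:small}
applies to them.

Let $g:\Phi_{R,n}(H)\to\Phi_{R,n}(G)$ be given. Over $R^0$ it comes from a
homomorphism $f^0$ of groups. The difference of the two inverse images of $f^0$
over $R^1$ is a cocycle in $\KKK^1$. By Lemma~\ref{Le:acyclic} we can change $f^0$
by an element of $\KKK^0$ so that the difference vanishes. Then $f^0$ descends to
$f:G\to H$, and $\Phi_{R,n}(f)=g$ by Corollary~\ref{Co:descent}.

Let $\MMM\in\DD_n(R)$ be given, and form $\KKK^\bullet$ with $\NNN=\MMM$. Choose
$G\in\BT_n(R^0)$ with an isomorphism $\Phi_{R^0,n}(G)\cong\MMM(R^0)$. Its inverse
images $G_0,\ldots,G_j$ over $R^j$ all have the window $\MMM(R^j)$. We call a
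homomorphism $G_k\to G_i$ \emph{admissible} if it induces the identity of
$\MMM(R^j)$. Admissible homomorphisms are invertible. By Corollary~\ref{Co:small}
they form a torsor under $\KKK^j$, and by the naturality asserted there,
\begin{equation}
\label{Eq:torsor}
(\alpha+b)(\alpha'+b')=\alpha\alpha'+(b+b')
\end{equation}
for composable admissible $\alpha,\alpha'$ and $b,b'\in\KKK^j$.

Choose an admissible $\alpha:G_1\to G_0$ over $R^1$, and define $c\in\KKK^2$ by
$\alpha_{01}\alpha_{12}=\alpha_{02}+c$. Computing
$\alpha_{01}\alpha_{12}\alpha_{23}$ in two ways gives
$c_{123}+c_{013}=c_{012}+c_{023}$. Thus $c$ is a cocycle, and by
Lemma~\ref{Le:acyclic} we have $c=b_{01}+b_{12}-b_{02}$ for some $b\in\KKK^1$.
By \eqref{Eq:torsor}, $\alpha-b$ is a descent datum on $G$. The descended group lies
in $\BT_n(R)$, and its image in $\DD_n(R)$ is isomorphic to $\MMM$ by
Corollary~\ref{Co:descent}.
\end{proof}

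\subsection{The criterion for faithfulness}

\begin{Lemma}
\label{Le:kill}
Let $S$ be a semiperfect $\FF_p$-algebra with $p^{n-m}\Ft_n(S)=0$ for some
$m\le n$. Then each $f:G\to H$ in $\BT_n(S)$ with $\Phi_{S,n}(f)=0$ vanishes on
$G[p^m]$.
\end{Lemma}

\begin{proof}
Write $S=\varinjlim S_\lambda$ with small $\FF_p$-algebras $S_\lambda$. For some
$\lambda$, $f$ comes from a homomorphism $f_\lambda$ with
$\Phi_{S_\lambda,n}(f_\lambda)=0$. By \eqref{Eq:K-equal}, $f_\lambda$ is represented
by a finite sum $\sum t^{(i)}\otimes h_i$ with $t^{(i)}\in\Ft_n(S_\lambda)$.
Its truncation is represented by $\sum p^{n-m}t^{(i)}\otimes h_i$. The Witt vectors
$p^{n-m}t^{(i)}$ vanish over $S$, and they have finitely many non-zero coordinates
by Lemma~\ref{Le:torsion}. So they vanish after $\lambda$ is increased.
\end{proof}

\begin{Thm}
\label{Th:criterion}
For a base ring $R$ the following are equivalent.
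\begin{enumerate}
\item The functor $\Phi_{R,n}$ is an equivalence.
\item It is injective on $\Hom(\ZZ/p^n,\mu_{p^n})$.
\item $\Fa_n(R)=0$.
\end{enumerate}
\end{Thm}

\begin{proof}
Clearly (1) implies (2). Assume (3), and let $\Phi_{R,n}(f)=0$. By
Theorem~\ref{Th:main}, (1) follows if we show that $f=0$. By
Corollary~\ref{Co:descent} we may pass to a semiperfect root cover $S$. Then
$\Fa_n(S/p)=0$, so $f$ vanishes over $S/p$ by \eqref{Eq:a-t} and
Lemma~\ref{Le:kill}. Write $S=\varinjlim S_\lambda$ with small $S_\lambda$. For large
$\lambda$, $f$ comes from an element of the first term of \eqref{Eq:K-mixed} for
$S_\lambda$. Since $\varinjlim\Fa_n(S_\lambda)=0$, we get $f=0$.

Assume (2). The windows of $\QQ_p/\ZZ_p$ and of $\mu_{p^\infty}$ are given by
$(L,T,\Psi)=(0,A,\sigma)$ and $(A,0,\sigma)$. So in this case $\HHH=A/p^n$,
$\LLL=S/p^n$, and $d=1-\sigma_1$. For any base ring $R'$ let
$\KKK(R')\subseteq\mu_{p^n}(R')$ be the kernel of $\Phi_{R',n}$. If $R'$ is finitely
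generated, we apply $H^0$ to the sequences of Lemma~\ref{Le:acyclic}. This gives an
exact sequence
\begin{equation}
\label{Eq:K-global}
0\to\Fa_n(R')\cap pR'\to\KKK(R')\to\KKK(R'/p)\to0.
\end{equation}
If $pR'=0$, it also gives a subgroup
$\Ft=H^0(\Ft_n(R'^\bullet))\subseteq W(R')[p^n]$ with the following properties:
its elements have finitely many non-zero coordinates, $\Ft^-\subseteq\Ft$, the map
$\Ft\to\Fa_n(R')$ is surjective, and
\begin{equation}
\label{Eq:K-AH}
\KKK(R')=\Ft/(1-V)\Ft^-.
\end{equation}
These statements extend to arbitrary $R'$ by taking the colimit over its finite
subsets, using the subrings and the root covers which they define.

By \eqref{Eq:K-global} we have $\Fa_n(R)\cap pR=0$ and $\KKK(R/p)=0$. Since
$\Fa_n(R)$ maps into $\Fa_n(R/p)$, we may assume that $pR=0$, and it suffices to
show that $\Ft=0$. Let $t\in\Ft$. Its coordinates generate a nilpotent ideal $\Fb$.
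By \eqref{Eq:K-AH}, for each $k$ we can write $t=(1-V)^kt'$ with $t'\in\Ft$. Then
$t'=(1+V+V^2+\cdots)^kt$ has coordinates in $\Fb$. In $W(\Fb/\Fb^2)$ addition is
componentwise, so the vectors of finite support are the polynomials in $V$ with
coefficients in $\Fb/\Fb^2$. The image of $t$ is such a polynomial which is
divisible by all powers of $1-V$, so it is zero. Thus $\Fb=\Fb^2$, and $t=0$.
\end{proof}

\begin{Prop}
\label{Pr:vanishing}
The ideal $\Fa_n(R)$ is nil, and in particular it vanishes if $R$ is reduced. It
also vanishes if $R=\tilde R/p^r$ for a flat $\ZZ/p^{r+n}$-algebra $\tilde R$.
\end{Prop}

\begin{proof}
By passing to a root cover, which lifts to $\tilde R$ in the second case, we may
assume that $R$ is semiperfect. A Witt vector over $R/p$ which is killed by $p^n$
has nilpotent coordinates. This gives the first assertion. In the second case
$A(R)\to R$ factors through the PD extension $\tilde R$ of $R/p$, and
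$\tilde R[p^n]=p^r\tilde R$.
\end{proof}

\section{\texorpdfstring{$p$}{p}-divisible groups and finite group schemes}

For $G,H\in\BT(R)$ let $\KKK_n\subseteq\Hom(G[p^n],H[p^n])$ be the kernel of
$\Phi_{R,n}$.

\begin{Thm}
\label{Th:limit}
For every base ring $R$ the functor $\Phi_R:\BT(R)\to\DD(R)$ is essentially
surjective. If $\Phi_R(G)\cong\Phi_R(H)$, then $G[p^n]\cong H[p^n]$ for all $n$.
There is an exact sequence
\[
0\to\varprojlim\KKK_n\to\Hom(G,H)\to\Hom(\Phi_R(H),\Phi_R(G))\to
{\varprojlim}^1\,\KKK_n.
\]
\end{Thm}

\begin{proof}
For two windows the groups $C^0$ and $C^1$ are $p$-adically complete. Hence
\begin{equation}
\label{Eq:Hom-limit}
\Hom(\MMM,\NNN)=\varprojlim\Hom(\MMM/p^n,\NNN/p^n)
\end{equation}
for $\MMM,\NNN\in\DD(R)$. The last two assertions now follow from
Theorem~\ref{Th:main}. Given $\MMM$, that theorem provides groups
$G_n\in\BT_n(R)$ with isomorphisms $\Phi_{R,n}(G_n)\cong\MMM/p^n$. It also provides
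isomorphisms $G_n\cong G_{n+1}[p^n]$ which induce the identity of $\MMM/p^n$. The
resulting $p$-divisible group $G$ satisfies $\Phi_R(G)\cong\MMM$ by
\eqref{Eq:Hom-limit}.
\end{proof}

\begin{Cor}
\label{Co:limit}
The functor $\Phi_R$ is an equivalence in each of the following cases.
\begin{enumerate}
\item $\Fa_n(R)=0$ for all $n$.
\item $R$ is a semiperfect $\FF_p$-algebra and $\Ker(\phi)$ is nilpotent.
\item $R$ is an $\FF_p$-algebra whose nilradical is killed by some $\phi^c$.
\end{enumerate}
\end{Cor}

Case (2) includes the iso-balanced rings and is due to Lau \cite{Lau:Divided}.

\begin{proof}
It suffices to find for each $m$ an $n\ge m$ such that $\KKK_n\to\KKK_m$ is zero.
In case (1) we have $\KKK_m=0$ by Theorem~\ref{Th:criterion}. In case (2) choose $n$
with $J^{p^n}\subseteq\phi^m(J)$. Then \eqref{Eq:coordinates} gives
$p^{n-m}\Ft_n(R)=0$, and Lemma~\ref{Le:kill} applies. In case (3) let $\Fb$ be the
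nilradical and $S$ a semiperfect root cover of $R$. We have $\Ft_n(S/\Fb S)=0$ by
Proposition~\ref{Pr:vanishing}, Corollary~\ref{Co:descent}, and \eqref{Eq:a-t}. So
$\Ft_n(S)\subseteq W(\Fb S)$ is killed by $p^c$, and Lemma~\ref{Le:kill} applies
with $n=m+c$.
\end{proof}

An \emph{isogeny} of windows is a homomorphism $u$ for which there is a $v$ with
$uv=p^k$ and $vu=p^k$ for some $k$. Zariski locally, every finite locally free
commutative $p$-group scheme is the kernel of an isogeny of $p$-divisible groups
\cite[Theorem~3.1.1]{BBM}.

\begin{Thm}
\label{Th:finite}
Let $S$ be semiperfect. The functor $\Phi_S$ from kernels of isogenies in $\BT(S)$
to prewindows which are cokernels of isogenies in $\Win(S)$ is an equivalence if
and only if the $p$-power torsion of $A(S)$ maps to zero in $S$.
\end{Thm}

\begin{proof}
The condition is necessary by Lemma~\ref{Le:lift} and Theorem~\ref{Th:criterion}.
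Assume that it holds. Then $\BT(S)\to\Win(S)$ is an equivalence by
Corollary~\ref{Co:limit}, so Lemma~\ref{Le:coker} gives essential surjectivity.
By resolving the target of a homomorphism, full faithfulness is reduced to the
bijectivity of
\[
\Hom(K,H)\to\Hom(\u M,\Phi_S(K)),\qquad f\mapsto f^*,
\]
in the situation of Proposition~\ref{Pr:Hom}. Since $C(\u M,-)$ is exact, an element
of the target lifts to some $x\in C^0(\u M,\u N^0)$ with
$dx\in uC^1(\u M,\u N^1)$. So the map is surjective by that proposition.
For large $k$ there is an epimorphism $v:G^1[p^k]\to K$. If $f^*=0$, then
$\Phi_{S,k}(fv)=0$. Hence $fv=0$ by Theorem~\ref{Th:criterion}, and $f=0$.
\end{proof}

\section{Counterexamples}

\subsection{Rings with large torsion ideals}

We fix $n\ge1$ and put $\ell=2n+1$ and $r=2p^\ell-1$. Define polynomials
$s_k\in\ZZ[x_1,\ldots,x_r]$ by
\[
[x_1]+\cdots+[x_r]=(s_0,s_1,s_2,\ldots).
\]
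Then $s_k$ is homogeneous of degree $p^k$. Let $P_n$ be the colimit perfection of
$\FF_p[x_1,\ldots,x_r]/(s_0,\ldots,s_{\ell-1})$, and let
\[
S_n=P_n/(x_1,\ldots,x_r).
\]
This is a small ring, graded by $\ZZ[1/p]_{\ge0}$, with $\FF_p$ in degree zero.
The construction is in the spirit of Koblitz's ideal without divided powers; see
\cite{BO,Langer}. The second half of the next proof is the argument behind
Fedder's criterion \cite{Fedder}.

\begin{Lemma}
\label{Le:nonzero}
The element $s_\ell^{1/p}\in S_n$ is not zero.
\end{Lemma}

\begin{proof}
We first work in the torsion free ring
$\ZZ_{(p)}[x_1,\ldots,x_r]/(x_1^2,\ldots,x_r^2)$. There the ghost components of
$\sum[x_i]$ are $(s_0,0,0,\ldots)$. Hence $s_k=c_ks_0^{p^k}$, where $c_0=1$ and
\[
p^kc_k=-\sum_{j<k}p^jc_j^{p^{k-j}}.
\]
By induction, $c_k$ has valuation $-(p^k-1)/(p-1)$, because the valuations of the
summands decrease strictly with $j$. Let $g=(s_0\cdots s_{\ell-1})^{p-1}$.
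By Legendre's formula, $gs_\ell$ is a unit multiple of $s_0^r/r!=x_1\cdots x_r$.

Now we work in $\FF_p[x_1,\ldots,x_r]$ and write $\Fm^{[q]}=(x_1^q,\ldots,x_r^q)$.
We have shown that $gs_\ell\notin\Fm^{[p]}$. If $h\notin\Fm^{[q]}$ for a power $q$
of $p$, then $h^pg\notin\Fm^{[pq]}$. Indeed, since the Frobenius is flat,
\[
(\Fm^{[pq]}:h^p)=(\Fm^{[q]}:h)^{[p]}\subseteq\Fm^{[p]},
\]
and $g\notin\Fm^{[p]}$. By induction we obtain, for every power $q$ of $p$,
\[
s_\ell^q\,(s_0\cdots s_{\ell-1})^{pq-1}\notin\Fm^{[pq]}.
\]
Since $s_k^{pq}\in\Fm^{[pq]}$, it follows that
$s_\ell^q\notin\Fm^{[pq]}+(s_0,\ldots,s_{\ell-1})$ for all $q$. This means that
$s_\ell\notin\Fm^{[p]}P_n$, as required.
\end{proof}

\begin{Lemma}
\label{Le:t}
There is a $t\in\Ft_n(S_n)$ with $t_0^{p^{n-1}}\ne0$ whose coordinates are
homogeneous of positive degree. In particular $\Fa_n(S_n)\ne0$.
\end{Lemma}

\begin{proof}
In $W(P_n)$ we have $\sum[x_i]=V^\ell(b)$ with $b=(s_\ell,s_{\ell+1},\ldots)$. We
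apply $\sigma_1^{n+1}$ in $A(S_n)$. By \eqref{Eq:sigma1} the left side becomes
$p^n\nu$ with $\nu\in\FN$. The right side becomes $V^n(b)=p^n\sigma^{-n}(b)$.
So $\sigma^{-n}(b)-\nu$ is killed by $p^n$. Its image $t$ in $W(S_n)$ has the
coordinates $s_{\ell+k}^{1/p^n}$, and Lemma~\ref{Le:nonzero} applies.
\end{proof}

Thus no $\Phi_{S_1,n}$ is faithful, although $\Phi_{S_1}$ is an equivalence. Since
$\Fa_1$ commutes with filtered colimits, there is also a finite subring
$R\subseteq S_1$ with $\Fa_1(R)\ne0$.

\begin{Remark}
\label{Rk:not-full}
Over $S=S_1$, the functor $\Phi_S$ is not surjective on $\Hom(\ZZ/p^n,\mu_p)$ for
large $n$. Indeed, let $\KKK\subseteq\mu_{p^n}(S)$ be the kernel of $\Phi_{S,n}$.
The map in question is $\mu_p(S)\to(\mu_{p^n}(S)/\KKK)[p]$. The group $\KKK$ is
non-trivial by Theorem~\ref{Th:criterion}. It is a quotient of $\Ft_n(S)$, so it is
killed by $p^c$ with $c$ as in Lemma~\ref{Le:torsion}. Choose
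$\zeta\in\KKK\setminus\KKK^p$ and $\eta\in S$ with $\eta^p=\zeta$. For $n>c$ the
class of $\eta$ lies in the target but not in the image.
\end{Remark}

\subsection{Groups with isomorphic windows}

Let $\Lambda=\FF_p[\tau^{1/p^\infty}]$. Let $H\in\BT(\Lambda)$ be the group whose
window has free modules $L$ and $T$ with generators $l$ and $m$, and
\[
\Psi(l)=m,\qquad\Psi(m)=l-[\tau]m.
\]
It has height $2$ and dimension $1$. It is ordinary where $\tau\ne0$ and
supersingular at $\tau=0$. Put $B_n=S_n\otimes\Lambda$. This is a small ring, graded
with $\Lambda$ in degree zero, and we use the resulting augmentation
$B_n\to\Lambda$. We identify points of $H[p^n]$ with homomorphisms
$p^{-n}\ZZ/\ZZ\to H[p^n]$ by evaluation at $p^{-n}$.

\begin{Lemma}
\label{Le:z}
There is a point $z_n\in H[p^n](B_n)$ which vanishes over $\Lambda$ and satisfies
$\Phi_{B_n,n}(z_n)=0$ and $p^{n-1}z_n\ne0$.
\end{Lemma}

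\begin{proof}
Evaluation at $l$ and $m$ identifies the complex $C$ for $\QQ_p/\ZZ_p$ and $H$ with
\[
I\oplus A\to A\oplus A,\qquad
(\alpha,\beta)\mapsto
(\alpha-[\tau]\sigma_1(\alpha)-\sigma(\beta),\ \beta-\sigma_1(\alpha)).
\]
Let $z_n$ be the class of $(t,0)$ in \eqref{Eq:K-equal}, with $t$ from
Lemma~\ref{Le:t}. Only the last property needs proof. The point $p^{n-1}z_n$ is the
truncation of $z_n$ to level $1$, which is the class of $(p^{n-1}t,0)$. If it
vanishes, there are $\alpha,\beta\in\Ft_1(B_n)$ with $\alpha=V\beta$ and
\[
V\beta-[\tau]\beta=p^{n-1}t;
\]
here we used that $p\beta=0$ implies $\sigma(\beta)=0$. The first non-zero
coordinate on the right is $t_0^{p^{n-1}}\in S_n$. Since $\tau$ is not a zero
divisor in $B_n$, the first non-zero coordinate on the left is divisible by $\tau$.
This is a contradiction.
\end{proof}

\begin{Lemma}
\label{Le:no-tower}
Let $y_k\in H(B_n)$ for $k\ge k_0$ be points which vanish over $\Lambda$ and satisfy
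$py_{k+1}=y_k$. Then all $y_k$ are zero.
\end{Lemma}

\begin{proof}
In a coordinate of the formal group of $H$ we have $[p](X)=hX^p+\cdots$, where the
Hasse invariant $h\in\Lambda$ is non-zero and vanishes at $\tau=0$. The augmentation
ideal of $B_n$ is nil. So the $y_k$ are points of the formal group, and we view them
as elements of that ideal.

Assume that some $y_k$ is non-zero. Then so are all later ones. Let $\bar y_k$ be
the non-zero homogeneous component of $y_k$ of lowest degree. We have
$\deg\bar y_k\ge p\deg\bar y_{k+1}$, so $\deg\bar y_k<1$ for large $k$. In degrees
less than $1$, the ring $B_n$ agrees with $P_n\otimes\Lambda$, which is reduced and
free over $\Lambda$. Hence $\bar y_k=h\bar y_{k+1}^p$ in $P_n\otimes\Lambda$ for
large $k$. Then $\bar y_k$ is divisible by all powers of $h$, which is impossible.
\end{proof}

\begin{Thm}
\label{Th:example}
Over the countable semiperfect ring
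$R=\Lambda\otimes S_1\otimes S_2\otimes\cdots$ there is a $p$-divisible group $E$
which is not isogenous to $E'=H_R\oplus\QQ_p/\ZZ_p$, although
$\Phi_R(E)\cong\Phi_R(E')$.
\end{Thm}

\begin{proof}
We define $E$ by $E[p^n]=H_R[p^n]\oplus(\ZZ/p^n)e_n$, where the inclusion into
$E[p^{n+1}]$ is the natural one on $H_R[p^n]$ and is given by
\[
e_n\mapsto pe_{n+1}+z_n.
\]
This is an extension of $\QQ_p/\ZZ_p$ by $H_R$. Let $\theta_n:E[p^n]\to E'[p^n]$ be
the isomorphism which is the identity on $H_R[p^n]$ and sends $e_n$ to $p^{-n}$.
The restriction of $\theta_{n+1}$ differs from $\theta_n$ by a homomorphism which
factors through $z_n$. So the isomorphisms $\Phi_{R,n}(\theta_n)$ are compatible,
and \eqref{Eq:Hom-limit} gives $\Phi_R(E)\cong\Phi_R(E')$.

Assume that there is an isogeny $E'\to E$, and let $g$ be its restriction to
$\QQ_p/\ZZ_p$. Since $\Spec R$ is connected, the composition of $g$ with
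$E\to\QQ_p/\ZZ_p$ is an element of $\ZZ_p$. It is non-zero because $H$ is connected
at $\tau=0$, and after scaling we may assume that it equals $p^a$. Write
$g(p^{-k})=y_k+p^ae_k$ with $y_k\in H[p^k](R)$. Then
\begin{equation}
\label{Eq:y}
py_{k+1}-y_k=p^az_k\qquad(k\ge1).
\end{equation}
We subtract from each $y_k$ its image under $R\to\Lambda\to R$. This preserves
\eqref{Eq:y}, and now all $y_k$ vanish over $\Lambda$.

Choose $n>a$ such that $y_{a+1}$ is defined over
$\Lambda\otimes S_1\otimes\cdots\otimes S_{n-1}$. We apply the homomorphism
$R\to B_n$ given by the augmentations of the $S_k$ with $k\ne n$. It kills $y_{a+1}$
and all $z_k$ with $k\ne n$. By Lemma~\ref{Le:no-tower} it also kills $y_k$ for
$k>n$. Over $B_n$, \eqref{Eq:y} now gives $y_n=-p^az_n$ and
\[
0=y_{a+1}=p^{n-a-1}y_n=-p^{n-1}z_n.
\]
This contradicts Lemma~\ref{Le:z}.
\end{proof}

\end{document}
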